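\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\XX}{\mathbb X}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dm}{\,\mathrm dm}
\newcommand{\KL}{\mathrm{KL}}

\title{Joint maximum likelihood estimation of the Mat\'ern parameters\\
from arbitrary designs on a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Mat\'ern process, periodized or not, is observed without noise at $n$ distinct points of a
bounded domain of any dimension, and its three parameters are estimated jointly by maximum
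likelihood. When the regularity and the range are searched over compact intervals, the
regularity estimate is shown to converge at rate $\sqrt n$, with Gaussian tails, uniformly over
all designs. Asymptotic normality is then proved when the smallest distance $q_n$ between two
points satisfies $\ln(1/q_n)=o(\sqrt n)$. Nothing else is required of the design if the
dimension is at most three or if the designs are nested, and the parameter space may be the
whole of $(0,+\infty)^3$. An example shows that $o(\sqrt n)$ cannot be replaced by
$O(\sqrt n)$. Earlier results on this estimator concern grids and quasi-uniform designs.
\end{abstract}

\tableofcontents

\section{Introduction}

In kriging, the covariance function is usually fitted to the data that are to be interpolated.
The standard candidates are the Mat\'ern functions, whose spectral densities are
\begin{equation}\label{eq:matern}
f_\theta\colon\omega\in\RR^d\mapsto\frac{\phi}{(\alpha^2+|\omega|^2)^{\nu+d/2}},
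\qquad \theta=(\nu,\phi,\alpha)\in(0,+\infty)^3,
\end{equation}
in the parameterization of \citet{stein}. Here $\nu$ is the regularity, $\phi$ the amplitude
and $\alpha$ an inverse range. This article is about the maximum likelihood estimate
$\hat\theta_n$ in the fixed-domain framework, where the $n$ observation points stay in a
bounded set.

If the true regularity $\nu_0$ is known and $d\le3$, the amplitude estimate is asymptotically
normal wherever the points are placed \citep{zhang,wangloh,kaufman}. For an unknown regularity,
the available results depend on the geometry of the design. \citet[Section~6.7]{stein} computed
the Fisher information of a periodized model on a regular grid and conjectured the corresponding
normal limit for $d\le3$. With $\phi$ and $\alpha$ held fixed, $\hat\nu_n$ was shown to be
consistent on such grids by \citet{chen}, and on quasi-uniform designs of closed manifolds by
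\citet{korte}; see also \citet{karvonen}. \citet{petit} treated the joint estimation, and proved
Stein's conjecture on the circle for $\nu$ and $\alpha$ restricted to compact intervals.

Two recent works remove the periodicity. \citet{simas} prove the asymptotic normality of the
regularity and amplitude estimates on regular grids of a cube, the other parameters being fixed.
\citet{castruccio} develops an efficiency theory for a broad class of spectral densities, with
or without noise. His general theorem is conditional on the growth of the information and on
the absence of distant near-maximizers of the likelihood, and it confines nuisance parameters to
a compact set. For the noiseless Mat\'ern model with unknown regularity, it yields the
efficiency of maximum likelihood on grids and on quasi-uniform designs, in every dimension. To
our knowledge, this is the strongest earlier result on our problem.

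Quasi-uniformity means that the largest hole and the smallest spacing have the same order. It
fails for independent uniform points, for clustered networks, and for points along curves.
\citet{loh} handle some random designs, but with estimators based on quadratic variations.
\citet{korte} expect that any sequence of sites should suffice for the likelihood to recover the
regularity, and point out that new techniques are needed to prove it.

This article makes three contributions. First, Theorem~\ref{thm:rate} shows that the joint
estimate satisfies $\EE\exp(cn(\hat\nu_n-\nu_0)^2)\le C$ for \emph{every} design, with constants
that do not depend on it. Second, Theorem~\ref{thm:clt} gives asymptotic normality when the
smallest spacing is $\exp(-o(\sqrt n))$, and it allows the likelihood to be maximized over all of
$(0,+\infty)^3$. It contains the main theorem of \citet{petit} and gives Stein's conjecture
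without any bound on the parameters. Third, Proposition~\ref{prop:sharp} shows that the threshold
$\sqrt n$ is exact.

Section~\ref{sec:model} describes the model. Section~\ref{sec:method} introduces the objects that
replace the discrete Fourier transform, and Section~\ref{sec:results} states the results.
Section~\ref{sec:conclusion} discusses what remains open. All proofs are in
Appendix~\ref{app}.

\section{Gaussian process interpolation on the cube and on the torus}\label{sec:model}

\subsection{Framework}

Two settings are treated together. Either $\XX=[0,1]^d$ and $m$ is the Lebesgue measure on
$\RR^d$, or $\XX=\RR^d/\ZZ^d$ and $m$ is the counting measure on $\ZZ^d$. The covariance
function is
\[
k_\theta(x)=\int e^{2\pi i\omega\cdot x}f_\theta(\omega)\dm(\omega).
\]
The first setting covers any bounded subset of $\RR^d$ after a change of units. The second is the
periodized model of \citet{stein} and \citet{petit}. Distances in $\XX$ are measured with the
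supremum norm.

A \emph{design} is a set of $n$ distinct points $x_1,\dots,x_n$ of $\XX$, and $q_n$ is the
smallest distance between two of them. The data are $Z=(\xi(x_1),\dots,\xi(x_n))^{\mathsf T}$,
where $\xi\sim\mathrm{GP}(0,k_{\theta_0})$ and $\theta_0=(\nu_0,\phi_0,\alpha_0)$. The matrix
$K_\theta=(k_\theta(x_i-x_j))_{i,j}$ is positive definite for every $\theta$.

\subsection{Maximum likelihood estimation}

It is convenient to work with the log-likelihood ratio
\[
\ell(\theta)=-\tfrac12\ln\det(K_{\theta_0}^{-1}K_\theta)
-\tfrac12Z^{\mathsf T}(K_\theta^{-1}-K_{\theta_0}^{-1})Z .
\]
A maximum likelihood estimate $\hat\theta_n=(\hat\nu_n,\hat\phi_n,\hat\alpha_n)$ is any measurable
maximizer of $\ell$ over a set $\Theta$. It is defined arbitrarily when there is no maximizer.
The letters $N$ and $A$ always denote compact subintervals of $(0,+\infty)$, and $A$ may be a
single point. If $\Theta=N\times(0,+\infty)\times A$, then a maximizer exists almost surely,
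because the profile likelihood is continuous on $N\times A$ when $Z\ne0$.

Let $\mathcal I_n$ be the Fisher information matrix of $Z$ at $\theta_0$ in the coordinates
$(\nu,\ln\phi,\alpha^2)$, with entries
$\frac12\tr(K_\theta^{-1}\partial_iK_\theta\,K_\theta^{-1}\partial_jK_\theta)$. Let
$\mathcal J_n$ be its $2\times2$ block for $(\nu,\ln\phi)$.

\section{Studying the likelihood without discrete Fourier transforms}\label{sec:method}

\subsection{The scales of a design}

On a periodic grid, the matrices $K_\theta$ share their eigenvectors, and \citet{petit} computes
the limit of the profile likelihood. \citet{simas} obtain limits from the Toeplitz structure.
For a general design no limit need exist. We use inequalities instead, in which the design enters
only through one monotone sequence.

Order the points so that each $x_k$ is a design point farthest from $\{x_1,\dots,x_{k-1}\}$, and
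call this distance $r_k$. This is the maximin ordering, whose relevance to kernel matrices is
known from \citet{schafer}. Put $r_1=1$ and $t_k=-2\ln r_k$. Then $r_k$ is nonincreasing and
$r_n=q_n$. The first $k$ points are $r_k$-separated, and for $k\ge2$ the balls of radius $r_k$
around the first $k-1$ points cover the design. Counting the first $l$ points ball by ball gives
$l\le k(3r_k/r_l)^d$, that is,
\begin{equation}\label{eq:doubling}
t_l-t_k\ \ge\ \tfrac2d\ln(l/k)-\ln9,\qquad 1\le k\le l\le n .
\end{equation}
Thus every design has several scales, each carrying a fixed fraction of the points. This is why
a change of $\nu$ can never be offset by a change of $\phi$.

\subsection{Comparing two covariance matrices}

Given $\theta$ and $\theta'$, let $\lambda_1\ge\dots\ge\lambda_n$ be the logarithms of the
eigenvalues of $K_\theta^{-1}K_{\theta'}$, and put
$\rho(\theta,\theta')=(\sum_i\lambda_i^2)^{1/2}$. This is the affine-invariant distance between
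the two matrices. With the $\lambda_i$ of the pair $(\theta_0,\theta)$, the Bhattacharyya
divergence is
\begin{equation}\label{eq:D}
D(\theta)=-\ln\EE\,e^{\ell(\theta)/2}=\tfrac12\sum_i\ln\cosh(\lambda_i/2).
\end{equation}
Since $\ln\cosh x$ has the order of $\min(x^2,|x|)$, there is an absolute constant $C$ with
\begin{equation}\label{eq:rhoD}
\rho(\theta_0,\theta)\le C(1+D(\theta)).
\end{equation}

We follow the classical scheme that combines Hellinger affinities with metric entropy
\citep{lecam,ibragimov}. It needs two inputs, and both must be uniform in the design. The first is
a lower bound on $\rho$ and $D$. It comes from \eqref{eq:doubling} and from a dimension count,
which produces contrasts of the data in prescribed frequency bands. The second is an entropy
bound. A Lipschitz argument cannot give it, since the derivative of the likelihood in $\nu$ has
no bound independent of $q_n$. We use the fact that, after a suitable normalization, $K_\theta$ is
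almost decreasing in $\nu$, and that squared distances nearly add up along such a family.

\section{Main results}\label{sec:results}

\subsection{Standing assumptions}

The dimension $d\ge1$ and the parameter $\theta_0\in(0,+\infty)^3$ are arbitrary, and $\XX$ is
the cube or the torus. Designs are deterministic. Random designs independent of $\xi$ are covered
by conditioning. Designs of different sizes need not be related. We write $r_{k,n}$ for $r_k$ when
the size matters, with $r_{k,n}=0$ for $k>n$, and we put
\[
\Gamma_n^2=\sum_k r_{k,n}^4 .
\]
This quantity governs the information about $\alpha$. By \eqref{eq:doubling},
$r_{k,n}\le3k^{-1/d}$, so $\Gamma_n$ is bounded when $d\le3$.

\subsection{A convergence rate for every design}

\begin{theorem}\label{thm:rate}
Let $\Theta=N\times(0,+\infty)\times A$ with $\nu_0\in N$. If $d\ge4$, assume that
$\alpha_0\in A$. There are constants $c,C>0$, depending only on $d$, $N$, $A$ and $\theta_0$, such
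that
\[
\EE\exp\big(c\,n\,(\hat\nu_n-\nu_0)^2\big)\le C
\]
for every $n$ and every design of size $n$. In particular, along any sequence of designs,
$\hat\nu_n-\nu_0$ is $O_\PP(n^{-1/2})$ and is almost surely $O(\sqrt{\ln(n)/n})$.
\end{theorem}

The proof is in Appendix~\ref{app:rate}. Neither the rate nor the Gaussian order of the tails can
be improved, since $\sqrt n(\hat\nu_n-\nu_0)$ has a nondegenerate normal limit on the regular grid
of the circle \citep{petit}.

\begin{remark}\label{rem:fixed}
The proof also covers fixed, possibly wrong, values of $\phi$ and $\alpha$. If
$\Theta=N\times\{\phi_1\}\times\{\alpha_1\}$ and $\nu_0\in N$, then
$\hat\nu_n-\nu_0=O(1/\ln n)$ almost surely, in any dimension and along any sequence of designs.
This confirms the expectation of \citet{korte} for Gaussian data on the cube and the flat torus.
\end{remark}

\subsection{Asymptotic normality}

\begin{theorem}\label{thm:clt}
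Suppose that
\begin{equation}\label{eq:sep}
\ln(1/q_n)=o(\sqrt n).
\end{equation}
Let $\Theta=(0,+\infty)^3$, or let $\Theta=N\times(0,+\infty)\times A$ with $\nu_0$ interior to
$N$. Then a maximizer exists with probability tending to one, and the following statements hold.
\begin{enumerate}
\item[(i)] If $d\le3$, or more generally if $\sum_k\sup_nr_{k,n}^4<+\infty$, then
\[
\mathcal J_n^{1/2}\big(\hat\nu_n-\nu_0,\ \ln\hat\phi_n-\ln\phi_0\big)^{\mathsf T}
\leadsto\mathcal N(0,I_2).
\]
\item[(ii)] If $\Gamma_n\to+\infty$ and $\theta_0$ is interior to $\Theta$, then
\[
\mathcal I_n^{1/2}\big(\hat\nu_n-\nu_0,\ \ln\hat\phi_n-\ln\phi_0,\
\hat\alpha_n^2-\alpha_0^2\big)^{\mathsf T}\leadsto\mathcal N(0,I_3).
\]
\end{enumerate}
\end{theorem}

The proof is in Appendices~\ref{app:clt} and~\ref{app:free}. In case (i), the limit is the same
whether $\alpha$ is known, wrongly fixed, or estimated. On regular grids of the torus, the
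asymptotics of $\mathcal J_n$ are those computed by \citet[Section~6.7]{stein}, and (i) is his
conjecture.

For nested designs, the design condition of (i) or that of (ii) always holds. Indeed, if
$n\le n'$ and $2\le k\le n$, two of the first $k$ points of the smaller design lie in one of the
$k-1$ balls of radius $r_{k,n'}$ that cover the larger one. Hence $r_{k,n'}\ge r_{k,n}/2$, and
Fatou's lemma gives $\Gamma_n\to+\infty$ when the series in (i) diverges. If $d\ge4$ and the
designs become dense in some open set, a volume comparison gives
$\liminf_nr_{k,n}\ge ck^{-1/d}$, so again $\Gamma_n\to+\infty$.

Condition \eqref{eq:sep} holds almost surely for independent points drawn from any law that gives
mass $O(r^\gamma)$ to balls of radius $r$, for some $\gamma>0$. In that case $q_n$ eventually
exceeds a negative power of $n$, by the Borel--Cantelli lemma. This includes bounded densities,
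and the natural measures on smooth curves and on self-similar Cantor sets. The next result shows
that \eqref{eq:sep} cannot be relaxed.

\begin{prop}\label{prop:sharp}
Let $\XX=[0,1]$, $\nu_0<1$ and $\Theta=N\times(0,+\infty)\times\{\alpha_0\}$, with $\nu_0$
interior to $N$. For any $\kappa>0$, consider the designs
$\{j/n,\ 0\le j\le n-2\}\cup\{e^{-\kappa\sqrt n}\}$. There are no deterministic sequences
$a_n,b_n$ such that $a_n(\hat\nu_n-b_n)\leadsto\mathcal N(0,1)$.
\end{prop}

The proof is in Appendix~\ref{app:sharp}. At this threshold, one pair of points carries as much
information about $\nu$ as all the others together.

\section{Conclusion and perspectives}\label{sec:conclusion}

The likelihood recovers the regularity of a Mat\'ern process at rate $\sqrt n$ from any design. It
obeys the usual normal approximation under the separation condition \eqref{eq:sep}, which is
sharp, and no prior bound on the parameters is then needed.

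Some questions are not settled here. Theorem~\ref{thm:rate} keeps $\nu$ and $\alpha$ in compact
intervals, and we have removed this restriction only under \eqref{eq:sep}. For $d\ge4$, there are
non-nested designs to which neither case of Theorem~\ref{thm:clt} applies. Finally, we have not
extended the results of \citet{petit} on prediction with estimated parameters.

\appendix
\section{Proofs}\label{app}

\subsection{Notations and standard facts}

We write $\lesssim$ for an inequality up to a constant, and $\approx$ when it holds both ways.
Constants may depend on $d$, on $\theta_0$ and on quantities declared fixed. They never depend on
$n$, on the design, or on a varying parameter $\theta$. The operator and Frobenius norms are
$\|\cdot\|$ and $\|\cdot\|_F$. Put
\[
s=\nu+d/2,\qquad L_\alpha(\omega)=\ln(\alpha^2+|\omega|^2),\qquad v_\theta=k_\theta(0),
\]
and write $f_\theta(\Omega)$ for the value of $f_\theta$ at radius $\Omega$. For $\nu\in N$ we have
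$v_\theta/\phi\approx\alpha^{-2\nu}$, except on the torus with $\alpha\le1$, where
$v_\theta/\phi\approx\alpha^{-2s}$. In all cases,
\begin{equation}\label{eq:var}
1+|\ln(v_\theta/\phi)|\approx1+|\ln\alpha|,\qquad\nu\in N .
\end{equation}

A vector $c\in\RR^n$ is identified with the measure $\mu=\sum_ic_i\delta_{x_i}$, and $|\mu|$ is the
Euclidean norm of $c$. Let $V_k$ be the space of measures carried by $x_1,\dots,x_k$. Put
\[
Q_\theta(\mu)=c^{\mathsf T}K_\theta c=\int|\hat\mu|^2f_\theta\dm ,
\]
and, for $\mu\ne0$, let $\pi_{\mu,\theta}$ be the probability measure
$|\hat\mu|^2f_\theta\dm/Q_\theta(\mu)$.

For a pair $(\theta,\theta')$, we use the notations
\[
u=\nu'-\nu,\qquad\tau=\ln(\phi'/\phi),\qquad\beta=\alpha'^2-\alpha^2,\qquad
\Delta(\mu)=\ln\frac{Q_{\theta'}(\mu)}{Q_\theta(\mu)},
\]
and $\eta_k$ is the $k$th largest of the $|\lambda_i|$. When only one parameter $\theta$ is
mentioned, the pair is $(\theta_0,\theta)$. Simultaneous diagonalization shows that
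$\lambda_n\le\Delta\le\lambda_1$, and that $|\Delta|\le\eta_k$ on a subspace of codimension $k-1$.
Conversely, if $\Delta\le x$ on a subspace of codimension at most $j$, then $\lambda_{j+1}\le x$
by the min--max principle.

Three standard facts are used.

\begin{enumerate}
\item[(F1)] On positive definite matrices, $\|\ln(K^{-1/2}K'K^{-1/2})\|_F$ is a distance. It is
invariant under congruence and is at least $\|\ln K'-\ln K\|_F$ \citep[Section~6.1]{bhatia}.

\item[(F2)] Let $U$ be a standard Gaussian vector and
$\mathcal C(S)=U^{\mathsf T}SU-\tr S$ for symmetric $S$. Then
$\|\mathcal C(S)\|_{\psi_1}\lesssim\|S\|_F$, where
$\|X\|_{\psi_1}=\inf\{a>0:\EE e^{|X|/a}\le2\}$. If a set $\mathcal S$ of symmetric matrices
contains $0$ and has Frobenius diameter $\delta$ and packing numbers $\mathcal P(\epsilon)$, then
\[
\Big\|\sup_{S\in\mathcal S}|\mathcal C(S)|\Big\|_{\psi_1}
\lesssim\int_0^\delta\ln(1+\mathcal P(\epsilon))\,\mathrm d\epsilon
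\]
\citep[Corollary~2.2.5]{vdvw}.

\item[(F3)] A class of sets that shatters no four points cuts out $O(j^3)$ subsets from any $j$
points \citep[Sauer's lemma; see][Section~2.6.1]{vdvw}.
\end{enumerate}

If $Z=K_{\theta_1}^{1/2}U$, then, with $\KL(\theta_1,\theta)\ge0$ the Kullback--Leibler divergence,
\begin{equation}\label{eq:chaos}
\ell(\theta)-\ell(\theta_1)=-\KL(\theta_1,\theta)
-\tfrac12\,\mathcal C\big(K_{\theta_1}^{1/2}K_\theta^{-1}K_{\theta_1}^{1/2}-I\big).
\end{equation}

\subsection{Frequency bands and useful facts}

In this section $N$ and a number $\bar\alpha>\alpha_0$ are fixed. The first lemma says that $V_k$
lives below the frequency $1/r_k$, and that a subspace of codimension $O(k)$ lives above it.
Part~(a) is an inequality of Ingham type, and (c) is a standard use of local polynomial
approximation.

\begin{lem}\label{lem:bands}
Let $1\le k\le n$.
\begin{enumerate}
\item[(a)] There is $C_1\ge1$, depending only on $d$, such that
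$\int_{|\omega|\le\Omega}|\hat\mu|^2\dm\approx\Omega^d|\mu|^2$ for $\mu\in V_k$ and
$\Omega\ge C_1/r_k$.
\item[(b)] If $\nu\in N$, $\alpha r_k\le\bar\alpha$ and $\mu\in V_k$, then
$Q_\theta(\mu)\gtrsim\phi r_k^{2\nu}|\mu|^2$ and
$\pi_{\mu,\theta}(L_\alpha>t_k+x)\lesssim e^{-\nu x}$ for $x\ge0$.
\item[(c)] Fix $\bar\nu>0$ and an integer $p\ge1$. There are an integer $M=M(d,\bar\nu,p)$ and a
subspace $W_k$ of codimension at most $Mk$ such that
$\pi_{\mu,\theta}(e^{-pL_\alpha})\lesssim e^{-pt_k}$ for all $\mu\in W_k$, $\nu\le\bar\nu$ and
$\alpha>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\varphi$ be a smooth probability density supported in $(-1/2,1/2)^d$. For $h\le r_k$, the
functions $\varphi((\cdot-x_i)/h)$, $i\le k$, have disjoint supports. Parseval's identity gives
\[
\int|\hat\mu(\omega)|^2|\hat\varphi(h\omega)|^2\dm=h^{-d}\|\varphi\|_{L^2}^2|\mu|^2 .
\]
Taking for $h$ a small multiple of $1/\Omega$ gives the upper bound for every $\Omega\ge1/r_k$.
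Now take $h=C_1/\Omega$. Use the upper bound on dyadic shells, together with
$|\hat\varphi(\omega)|^2\lesssim|\omega|^{-d-1}$. The frequencies $|\omega|>\Omega$ then contribute
$O(C_1^{-1}h^{-d}|\mu|^2)$, which is less than half of the total if $C_1$ is large. The lower
bound follows because $|\hat\varphi|\le1$.

(b) The first claim follows from (a) with $\Omega=C_1/r_k$. For $\Omega\ge C_1/r_k$, summing over
dyadic shells gives
$\int_{|\omega|>\Omega}|\hat\mu|^2f_\theta\dm\lesssim\phi\,\Omega^{-2\nu}|\mu|^2$. This proves the
second claim, since $L_\alpha>t_k+x$ implies $|\omega|^2>e^x/(2r_k^2)$ once $e^x\ge2\bar\alpha^2$.

(c) Let $h=1/\lceil3/r_k\rceil$. Take a smooth partition of unity $\chi_j=\chi(\cdot/h-j)$, with
$\chi_j$ supported in a cube $U_j$ of side $2h$. Keep only the cubes that meet the design. There
are $O(k)$ of them. Let $J=\lceil\bar\nu+d/2\rceil+p$, and let $\Pi_j$ be the orthogonal
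projection of $L^2(U_j)$ on the polynomials of degree less than $J$. Let $W_k$ consist of the
measures that annihilate the products of the retained $\chi_j$ with these polynomials. Put
$TF=\sum_j\chi_j(F-\Pi_jF)$. Then $\mu(F)=\mu(TF)$ for $\mu\in W_k$.

The claim is trivial if $\alpha r_k\ge1$, so suppose that $\alpha r_k<1$. The Bramble--Hilbert
lemma and the Leibniz rule give $|TF|_{H^i}\lesssim r_k^{l-i}|F|_{H^l}$ for the Sobolev seminorms
of integer orders $0\le i\le l\le J$. With
$\|F\|_\sigma^2=\int e^{\sigma L_\alpha}|\hat F|^2\dm$, we get, for integers
$0\le\sigma\le J-p$,
\[
\|TF\|_\sigma\lesssim(\alpha^\sigma r_k^{\sigma+p}+r_k^p)\,|F|_{H^{\sigma+p}}
\lesssim r_k^p\|F\|_{\sigma+p}.
\]
Interpolation between weighted $L^2$ spaces extends the outer inequality to real $\sigma$. Duality
at $\sigma=s$ gives $\|\mu\|_{-s-p}\lesssim r_k^p\|\mu\|_{-s}$ on $W_k$, which is the claim.
\end{proof}

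Unless stated otherwise, $W_k$ and $M$ correspond to $p=1$ and $\bar\nu=\max N$.

\begin{lem}\label{lem:mean}
Let $\nu,\nu'\in N$. For every $\mu\ne0$, there are numbers $b(\mu)\le a(\mu)$ such that
\[
\Delta(\mu)=\tau-u\,a(\mu)-\tfrac12\beta e^{-b(\mu)} .
\]
For a constant $C_0$, we have $b\ge t_k-C_0$ on $W_k$. If
$\max(\alpha,\alpha')r_k\le\bar\alpha$, we also have $a\le t_k+C_0$ on $V_k$.
\end{lem}

\begin{proof}
Let $(\theta_z)_{0\le z\le1}$ be the segment from $\theta$ to $\theta'$ in the coordinates
$(\nu,\ln\phi,\alpha^2)$. Differentiating $\ln Q_{\theta_z}(\mu)$ gives the identity, with
\[
a=\int_0^1\pi_{\mu,\theta_z}(L_{\alpha_z})\,\mathrm dz,\qquad
e^{-b}=\int_0^12s_z\,\pi_{\mu,\theta_z}(e^{-L_{\alpha_z}})\,\mathrm dz .
\]
Since $2s_z\ge1$, Jensen's inequality gives $b\le a$. The rest is Lemma~\ref{lem:bands}(b,c).
\end{proof}

The next lemma is the source of identifiability.

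\begin{lem}\label{lem:separation}
There is an integer $B$ with the following property. If $\nu,\nu'\in N$, $k\le n/B^4$ and
$\max(\alpha,\alpha')r_k\le\bar\alpha$, then
\[
|u|\le\eta_k,\qquad|\tau-u\,t_{B^3k}|\le2\eta_k,\qquad|\beta|e^{-t_{B^3k}}\le2\eta_k .
\]
\end{lem}

\begin{proof}
By \eqref{eq:doubling}, there is an integer $B_0>M$ such that $t_{B_0l}\ge t_l+C_0+2$ whenever
$B_0l\le n$. Put $B=B_0^3$. For $k\le l\le n/B$, the space $W_{B_0l}\cap V_{B_0^2l}$ has dimension
at least $B_0l\ge k$. It therefore contains some $\mu\ne0$ with
\[
|\Delta(\mu)|\le\eta_k,\qquad t_l+2\le b(\mu)\le a(\mu)\le t_{Bl}-2 .
\]
Let $\mu_1,\dots,\mu_4$ be such measures for $l=k,Bk,B^2k,B^3k$, with values $a_i$ and $b_i$. Put
$t=t_{B^2k}$ and $\gamma=|\beta|e^{-t}/2$.

Since $a_4-a_3\ge4$ and $b_3,b_4\ge t$, comparing $\Delta(\mu_3)$ with $\Delta(\mu_4)$ gives
$4|u|\le2\eta_k+\gamma$. Next, let $z=t-b_1\ge6$. Since $b_2\ge b_1+4$ and $0\le a_2-a_1\le z$,
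comparing $\Delta(\mu_1)$ with $\Delta(\mu_2)$ gives
\[
\gamma e^z/2\le2\eta_k+|u|z\le2\eta_k+(2\eta_k+\gamma)z/4 .
\]
As $e^z/2-z/4\ge2+z/2$, it follows that $\gamma\le\eta_k$. This proves the first and third claims.
It also gives $|\tau-ua_i|\le2\eta_k$ for $i=3,4$. The second claim follows because
$a_3\le t_{B^3k}\le a_4$.
\end{proof}

For $n\ge B^4$, define
\[
k_*=\lfloor n/B^4\rfloor,\qquad t_*=t_{B^3k_*}.
\]
We shall center $\ln\phi$ by subtracting $\nu t_*$. On a grid, this is essentially the centering
at the sampling frequency used by \citet{stein}, \citet{petit} and \citet{castruccio}.

Suppose that $\nu,\nu'\in N$ and that $\max(\alpha,\alpha')r_{k_0}\le\bar\alpha$ for some
$k_0\le k_*$. Then
\begin{equation}\label{eq:lower}
nu^2+n(\tau-ut_*)^2+\sum_{j=B^3k_0}^n\Big(u^2(t_*-t_j)_+^2+\beta^2e^{-2t_j}\Big)
\lesssim\rho(\theta,\theta')^2 .
\end{equation}
Indeed, $n\eta_{k_*}^2\lesssim\rho^2$ handles the first two terms. The lemma also gives
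$|u|(t_*-t_{B^3k})\le4\eta_k$ for $k_0\le k\le k_*$. So the $j$th term of the sum is at most
$20\eta_k^2$, with $k=\min(\lfloor j/B^3\rfloor,k_*)$. Each $k<k_*$ occurs $B^3$ times, and $k_*$
occurs at most $n$ times.

\subsection{Proof of Theorem~\ref{thm:rate}}\label{app:rate}

\subsubsection{Proof of the theorem}

Let $A'$ be a compact interval containing $A$ and $\alpha_0$. Take $\bar\alpha>\max A'$ and
$k_0=1$. Since $N$ is bounded, we may assume that $n\ge B^4$. By \eqref{eq:rhoD} and
Lemmas~\ref{lem:entropy} and~\ref{lem:maximal} below,
\begin{equation}\label{eq:Y}
\EE\,Y\lesssim1,\qquad\text{where }\
Y=\sup_{\theta\in N\times(0,+\infty)\times A'}e^{3\ell(\theta)/4+D(\theta)/4}\ge1 .
\end{equation}
For every $\theta_1\in\Theta$, we have $D(\hat\theta_n)\le4\ln Y-3\ell(\theta_1)$.

If $\alpha_0\in A$, take $\theta_1=\theta_0$. Otherwise, take $\theta_1=(\nu_0,\phi_0,\alpha_1)$
with $\alpha_1\in A$. Then $|\Delta|\lesssim1$ everywhere, and $|\Delta|\lesssim r_k^2$ on $W_k$ by
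Lemma~\ref{lem:mean}. Hence $\rho(\theta_0,\theta_1)\lesssim\Gamma_n$. If $\Gamma_n$ is bounded,
\eqref{eq:chaos} and (F2) give $\|\ell(\theta_1)\|_{\psi_1}\lesssim1$. We conclude that
\begin{equation}\label{eq:Dtight}
\|D(\hat\theta_n)\|_{\psi_1}\lesssim1\qquad
\text{if $\alpha_0\in A$ or if $\Gamma_n$ is bounded.}
\end{equation}
By Lemma~\ref{lem:separation}, at least $k_*$ of the $|\lambda_i|$ are no smaller than
$|\hat\nu_n-\nu_0|$, which is bounded. So $D(\hat\theta_n)\gtrsim n(\hat\nu_n-\nu_0)^2$ by
\eqref{eq:D}. This proves the inequality, and the Borel--Cantelli lemma gives the almost sure
rate. \qed

\begin{proof}[Proof of Remark~\ref{rem:fixed}]
Take $\theta_1=(\nu_0,\phi_1,\alpha_1)$. Since $f_{\theta_1}\approx f_{\theta_0}$, we have
$-\ell(\theta_1)\lesssim n+Z^{\mathsf T}K_{\theta_0}^{-1}Z$. By \eqref{eq:Y} and the
Borel--Cantelli lemma, $D(\hat\theta_n)=O(n)$ almost surely, so $\eta_{k_*}=O(1)$. As $\tau$ is
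constant, Lemma~\ref{lem:separation} gives $|u|t_*=O(1)$. Finally, $t_*\gtrsim\ln n$ for large $n$
by \eqref{eq:doubling}.
\end{proof}

\subsubsection{An entropy bound that does not depend on the design}

\begin{lem}\label{lem:entropy}
Let $\nu_0\in N$, $R\ge1$, $k_0\le\min(R,k_*)$ and $0<\epsilon\le1$. The set of parameters with
\[
\nu\in N,\qquad\rho(\theta_0,\theta)\le R,\qquad|\ln\alpha|\le R,\qquad\alpha r_{k_0}\le\bar\alpha
\]
has $\epsilon$-packing number $O((R/\epsilon)^{20})$ for $\rho$.
\end{lem}

\begin{proof}
Let $j_0=B^3k_0$, $\Lambda^2=n+\sum_{j\ge j_0}(t_*-t_j)_+^2$ and
$\Gamma^2=\sum_{j\ge j_0}e^{-2t_j}$. Map the set into $\RR^5$ by
\[
z(\theta)=\big(\sqrt n(\ln\phi-\nu t_*),\ \Lambda\nu,\ \Gamma\alpha^2,\ \ln\phi,\ \ln\alpha\big).
\]
Then $|z(\theta)-z(\theta_0)|\lesssim R$. For the first three coordinates this is
\eqref{eq:lower}. For the fourth, use \eqref{eq:var} and $|\ln(v_\theta/v_{\theta_0})|\le R$.

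Let $\theta,\theta'$ belong to the set, with $u=\nu'-\nu\ge0$. We bound only the \emph{positive}
$\lambda_i$. First,
\[
\lambda_1\le\sup_\omega\ln(f_{\theta'}/f_\theta)\le|\tau|+2s'|\ln(\alpha'/\alpha)|+2Ru .
\]
Second, Lemma~\ref{lem:mean} on $W_j$ gives, for $i>Mj$,
\[
\lambda_i\le|\tau-ut_*|+u(t_*-t_j)_++C_0u+|\beta|e^{C_0-t_j}.
\]
Use the first bound for $i\le Mj_0$, and the second for $Mj<i\le M(j+1)$ with $j\ge j_0$. This
yields
\[
\rho_+(\theta,\theta'):=\Big(\sum_i(\lambda_i)_+^2\Big)^{1/2}\lesssim R^{3/2}|z(\theta')-z(\theta)| .
\]
Cutting the range of $z$ into small cubes, we split the set into $O((R^{7/2}/\epsilon^2)^5)$
classes, in each of which $\nu\le\nu'$ implies $\rho_+(\theta,\theta')\le\gamma:=\epsilon^2/(16R)$.

Let $\theta_1,\dots,\theta_J$ be $\epsilon$-separated points of one class, sorted by increasing
$\nu$, with matrices $K_1,\dots,K_J$. For $j<J$, put
\[
S=\ln(K_j^{-1/2}K_1K_j^{-1/2}),\qquad S'=\ln(K_j^{-1/2}K_{j+1}K_j^{-1/2}).
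\]
Both have Frobenius norm at most $2R$. The negative part $S_-$ and the positive part $S'_+$ have
Frobenius norm at most $\gamma$. Hence
\[
\tr(SS')\le\tr(S_+S'_+)+\tr(S_-S'_-)\le4R\gamma=\epsilon^2/4 .
\]
By (F1),
\[
\rho(\theta_1,\theta_{j+1})^2\ge\|S-S'\|_F^2\ge\rho(\theta_1,\theta_j)^2+\epsilon^2/2 .
\]
Thus $J\le1+8R^2/\epsilon^2$. Multiplying by the number of classes completes the proof.
\end{proof}

\subsubsection{A maximal inequality}

\begin{lem}\label{lem:maximal}
Fix $p\ge1$. Let $\Theta'\subset(0,+\infty)^3$ and $J\ge2$. Suppose that, for all integers
$R\ge1$ and all $0<\epsilon\le1$, the set $\{\theta\in\Theta':D(\theta)\le R\}$ has
$\epsilon$-packing number at most $(JR/\epsilon)^p$ for $\rho$. Then
\[
\EE\sup_{\theta\in\Theta'}e^{3\ell(\theta)/4+D(\theta)/4}\lesssim J^{2p}.
\]
\end{lem}

\begin{proof}
Cover the shell $\{\theta\in\Theta':R-1\le D(\theta)<R\}$ by at most $(J^2R^2/c)^p$ subsets, each
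within distance $\epsilon_0=c/(JR)$ of one of its points. Here $c\le1$ is a constant to be chosen.
Consider one subset, with center $\theta_1$, and let $X$ be the supremum of
$\ell-\ell(\theta_1)$ over it.

On this subset, the map $\theta\mapsto K_{\theta_1}^{1/2}K_\theta^{-1}K_{\theta_1}^{1/2}$ is
Lipschitz from $\rho$ to the Frobenius norm, with an absolute constant. When the data have
parameter $\theta_1$, \eqref{eq:chaos} and (F2) therefore give
$\|X\|_{\psi_1}\lesssim\epsilon_0\ln(JR/\epsilon_0)$. For $c$ small enough, this implies
$\EE_{\theta_1}e^{3X/2}\le2$. By the Cauchy--Schwarz inequality and a change of measure,
\[
\EE\,e^{3(\ell(\theta_1)+X)/4}
\le\big(\EE\,e^{\ell(\theta_1)/2}\big)^{1/2}\big(\EE_{\theta_1}e^{3X/2}\big)^{1/2}
\le\sqrt2\,e^{-(R-1)/2}.
\]
Multiply by $e^{R/4}$, and sum over the subsets and over $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt} for bounded $\nu$ and $\alpha$}\label{app:clt}

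Let $\Theta=N\times(0,+\infty)\times A$, and keep $A'$, $\bar\alpha$ and $k_0=1$ from
Appendix~\ref{app:rate}. Condition \eqref{eq:sep} says that $\epsilon_n=(1+t_n)/\sqrt n\to0$.

\subsubsection{Local coordinates}

For a real radial function $g$, let $[g]$ be the symmetric matrix defined by
\[
c^{\mathsf T}K_{\theta_0}^{1/2}[g]K_{\theta_0}^{1/2}c=\int g\,|\hat\mu|^2f_{\theta_0}\dm .
\]
Its Rayleigh quotients are the $\pi_{\mu,\theta_0}(g)$, and $[1]=I$. If $|g|\le g'$, then
$-[g']\le[g]\le[g']$, so both norms of $[g]$ are at most those of $[g']$.

Put $L=L_{\alpha_0}$, $x=(L-t_n)_+$, $w=e^{-L}+e^{-t_n}$ and $\delta=\min(\nu_0,1)/4$. Then
\begin{equation}\label{eq:norms}
\|[e^{2\delta x}]\|\lesssim1,\qquad\|[w]\|_F\lesssim\Gamma_n,\qquad
\|[(t_*-L)_+]\|_F^2\lesssim n+\sum_{j\ge B^3}(t_*-t_j)_+^2 .
\end{equation}
The first bound is Lemma~\ref{lem:bands}(b) with $k=n$. The other two follow from
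Lemma~\ref{lem:bands}(c) and the min--max principle. For the second, note that
$ne^{-2t_n}\le\Gamma_n^2$. For the third, use $(t_*-L)_+\le(t_*-t_j)_++e^{t_j-L}$ on $W_j$, and
bound the first $MB^3$ eigenvalues by $t_*+O(1)\lesssim\sqrt n$.

Let $\sigma=\|[1+|L-t_*|]\|_F\ge\sqrt n$, and use the coordinates
\[
h=\big(\sqrt n(\tau-ut_*),\ \sigma u,\ \Gamma_n\beta\big).
\]
Put $g=\ln(f_\theta/f_{\theta_0})$ and
$\Sigma(h)=[e^g]=K_{\theta_0}^{-1/2}K_\theta K_{\theta_0}^{-1/2}$. The derivatives of $g$ at $h=0$
are
\[
g_1=n^{-1/2},\qquad g_2=(t_*-L)/\sigma,\qquad g_3=-s_0e^{-L}/\Gamma_n .
\]
Let $\Psi_i=[g_i]$. Call the indices $1,2$ \emph{active} in case (i), and all three active in case
(ii). Write $h=h^a+h^\circ$ for the decomposition into active and inactive coordinates. Since
$|L-t_*|\lesssim1+t_n+x$, the bounds \eqref{eq:norms} give
\begin{equation}\label{eq:Psi}
\|\Psi_i\|_F\lesssim1\ \text{ for all }i,\qquad\|\Psi_i\|\to0\ \text{ for active }i .
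\end{equation}

The Fisher information of the active coordinates is $G=(\frac12\tr\Psi_i\Psi_j)_{i,j}$. We claim
that its eigenvalues are bounded away from zero. Let $h=h^a$ and
$\|h\|_*=\|\sum_ih_i\Psi_i\|_F$. Apply \eqref{eq:lower} at the point $zh$ and let $z\to0$. This
gives \eqref{eq:lower} with $\|h\|_*^2$ on the right. Together with \eqref{eq:norms}, it shows
that, for large $n$,
\[
|h_1|+|h_3|+\sqrt n|u|+|u|\,\|[(t_*-L)_+]\|_F\lesssim\|h\|_* .
\]
(In case (ii) we used $\sum_{j\ge B^3}e^{-2t_j}\ge\Gamma_n^2-B^3$.) Since
$|L-t_*|=(L-t_*)+2(t_*-L)_+$, we also have
\[
|h_2|\le\sqrt n|u|+\|h_2\Psi_2\|_F+2|u|\,\|[(t_*-L)_+]\|_F\lesssim\|h\|_* ,
\]
because $\|h_2\Psi_2\|_F\lesssim\|h\|_*+|h_1|+|h_3|$. The claim follows.

\subsubsection{Tightness}

For fixed $R$, let $\mathcal H_n$ be the box where $|h_1|$, $\sqrt n|u|$ and $|h_3|$ are at most
$R$, and $\alpha\in A'$. By \eqref{eq:Dtight}, \eqref{eq:rhoD} and \eqref{eq:lower}, it contains
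the estimate $\hat h$ with probability as close to one as desired, if $R$ and $n$ are large.

On $\mathcal H_n$, we have $g=h_1/\sqrt n-u(L-t_*)-s(L_\alpha-L)$ and
$|L_\alpha-L|\lesssim|\beta|e^{-L}$. For $n$ so large that $|u|\le\delta$, it follows that
\[
|e^g-1|\lesssim\epsilon_n+|\beta|e^{-L}+n^{-1/2}e^{\delta x}.
\]
Moreover $\partial_2g=(t_*-L_\alpha)/\sigma$ and $\partial_3g=-se^{-L_\alpha}/\Gamma_n$. Using
$xe^{-L}\le w$ and $e^{\delta x}e^{-L}\le w$, we obtain
\begin{align*}
\sqrt n\,|e^g\partial_1g-g_1|&\lesssim\epsilon_ne^{2\delta x}+|\beta|w,\\
\sigma\,|e^g\partial_2g-g_2|&\lesssim\epsilon_n(1+|L-t_*|)+\epsilon_ne^{2\delta x}+(1+t_n)|\beta|w,\\
\Gamma_n\,|e^g\partial_3g-g_3|&\lesssim(\epsilon_n+|\beta|)w .
\end{align*}
Now use \eqref{eq:norms} and $\Gamma_n|\beta|\le R$. Uniformly on $\mathcal H_n$,
\begin{equation}\label{eq:deriv}
\|\partial_i\Sigma\|_F\lesssim1\ \text{ for all }i,\qquad
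\|\partial_i\Sigma-\Psi_i\|_F\to0\ \text{ for active }i .
\end{equation}
Consequently $\|\Sigma(h^\circ)-I\|_F\lesssim1$ and
\begin{equation}\label{eq:linear}
\Big\|\Sigma(h)-\Sigma(h^\circ)-\sum_{i\text{ active}}h_i\Psi_i\Big\|_F=o(|h^a|).
\end{equation}
The lower bound on $G$ now gives
$|h^a|\lesssim1+\|\Sigma(h)-I\|_F\le e^{\rho(\theta_0,\theta)}$ on $\mathcal H_n$. Hence
$\hat h=O_\PP(1)$.

\subsubsection{A quadratic expansion}

Restrict $h$ to a bounded box, with $\alpha\in A'$. It is contained in some $\mathcal H_n$, since
$\sigma\ge\sqrt n$. The spectrum of $\Sigma(h^\circ)$ is bounded away from zero, because
$f_\theta\approx f_{\theta_0}$ there. By \eqref{eq:Psi} and \eqref{eq:linear}, the same holds for
$\Sigma(h)$, and so $\|\Sigma^{-1}-I\|_F\lesssim1$. Then \eqref{eq:Psi} and \eqref{eq:deriv} give,
uniformly,
\begin{equation}\label{eq:inverse}
\|\Sigma^{-1}(\partial_i\Sigma)\Sigma^{-1}-\Psi_i\|_F\to0\qquad\text{for active }i .
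\end{equation}
We treat the two terms of \eqref{eq:chaos} in turn, with $\theta_1=\theta_0$.

The matrix $\Sigma(h)^{-1}-\Sigma(h^\circ)^{-1}+\sum_{i\text{ active}}h_i\Psi_i$ tends to zero
uniformly in Frobenius norm, by \eqref{eq:inverse}. It is Lipschitz in $h$ with a bounded
constant, by \eqref{eq:deriv}. By (F2), its image under $\mathcal C$ is $o_\PP(1)$ uniformly.

For active $i$, \eqref{eq:linear} and \eqref{eq:inverse} give
\[
\partial_i\KL=\tfrac12\tr\big((\Sigma-I)\Sigma^{-1}(\partial_i\Sigma)\Sigma^{-1}\big)
=(Gh^a)_i+\tfrac12\tr\big((\Sigma(h^\circ)-I)\Psi_i\big)+o(1).
\]
The last trace is zero in case (ii). In case (i), we have $|e^g-1|\lesssim e^{-L}$ at $h^\circ$.
So the singular values of $\Sigma(h^\circ)-I$ are bounded, and those of index above $2Mj$ are
$O(r_{j,n}^2)$. For every $k$, the trace is therefore
\[
O\Big(k\|\Psi_i\|+\Big(\sum_{j\ge k}\sup_nr_{j,n}^4\Big)^{1/2}\Big).
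\]
Letting $n$ and then $k$ tend to infinity shows that it is $o(1)$.

With $\zeta_i=\mathcal C(\Psi_i)/2$, we have proved that, uniformly on bounded boxes,
\begin{equation}\label{eq:lan}
\ell(h)=\ell(h^\circ)+h^a\cdot\zeta-\tfrac12h^a\cdot Gh^a+o_\PP(1).
\end{equation}
The vector $\zeta$ has covariance $G$. After diagonalization, each of its linear combinations is a
weighted sum of independent centered $\chi_1^2$ variables. The weights tend to zero uniformly by
\eqref{eq:Psi}, so $G^{-1/2}\zeta\leadsto\mathcal N(0,I)$ by Lyapunov's theorem.

The point $G^{-1}\zeta+\hat h^\circ$ belongs to $\Theta$ with probability tending to one.
Comparing it with $\hat h$ in \eqref{eq:lan} gives $\hat h^a=G^{-1}\zeta+o_\PP(1)$. Hence
$G^{1/2}\hat h^a\leadsto\mathcal N(0,I)$. The change of coordinates is linear, so the vector in the
theorem is the image of $G^{1/2}\hat h^a$ under a deterministic orthogonal matrix. It has the same
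limit. \qed

\subsection{Proof of Theorem~\ref{thm:clt} for $\Theta=(0,+\infty)^3$}\label{app:free}

In this section, $n$ is large enough that $t_n\le\sqrt n$.

\subsubsection{Proof of the theorem}

Let $R_n=\lceil160\ln n\rceil$. By \eqref{eq:rhoD} and Lemma~\ref{lem:global} below,
Lemma~\ref{lem:maximal} applies to $(0,+\infty)^3$ with $p=19$ and $J=O(n)$. Markov's inequality
gives
\[
\PP\big(\exists\theta:\ \ell(\theta)\ge0,\ D(\theta)>R_n\big)\lesssim n^{38}e^{-R_n/4}\to0 .
\]
By Lemma~\ref{lem:local} below and Lemma~\ref{lem:entropy}, Lemma~\ref{lem:maximal} also applies
to $\{D\le R_n\}$, now with $p=20$ and $J=O(1)$. So, for every fixed integer $R$,
\[
\limsup_n\PP\big(\exists\theta:\ \ell(\theta)\ge0,\ D(\theta)>R\big)\lesssim e^{-R/4}.
\]
By Lemma~\ref{lem:local} again, $\{D\le R\}$ lies in a set $N\times(0,+\infty)\times A_R$ that does
not depend on $n$, and that we may take with $\theta_0$ in its interior. Outside the event above,
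the maximizers over this set are exactly the maximizers over $(0,+\infty)^3$. Apply
Appendix~\ref{app:clt} to this set and let $R\to+\infty$. \qed

\subsubsection{The entropy of the whole family}

The following observation is used twice. Since $f_\theta$ decreases with the radius,
$\min(f_\theta,f_\theta(\Omega))$ is a mixture of indicators of centered balls of radius at least
$\Omega$.

\begin{lem}\label{lem:global}
For $R\ge1$ and $0<\epsilon\le1$, the set $\{\theta\in(0,+\infty)^3:\rho(\theta_0,\theta)\le R\}$
has $\epsilon$-packing number $O((nR/\epsilon)^{19})$ for $\rho$.
\end{lem}

\begin{proof}
Let $P$ be a large constant multiple of $nR/\epsilon$. On the set, $v_\theta\le e^P$, and
$K_\theta\ge e^{-P}I$ by Lemma~\ref{lem:bands}(b) applied to $\theta_0$. Also $n\le e^P$ and
$q_n\ge e^{-P}$. Put $\Omega=e^{7P}$, and let $w_-$ and $w_+$ be the integrals of $f_\theta$ over
$|\omega|<1/\Omega$ and over $|\omega|>\Omega$.

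The low frequencies contribute $w_-+O(v_\theta/\Omega)$ to each entry of $K_\theta$. For the high
frequencies, write
\[
f_\theta\mathbf 1_{|\omega|>\Omega}=\min(f_\theta,f_\theta(\Omega))
-f_\theta(\Omega)\mathbf 1_{|\omega|\le\Omega}.
\]
Both terms are mixtures of balls of radii $\Omega'\ge\Omega$, and have integral at most
$v_\theta$. The Fourier transform of such a ball at $x_i-x_j\ne0$ is $O(\Omega'^{\,d-1}/q_n)$, as
one sees by integrating or summing first along a coordinate that realizes the distance. So the
high frequencies contribute $O(v_\theta/(\Omega q_n))$ off the diagonal. Therefore
\[
K_\theta=w_-\mathbf 1\mathbf 1^{\mathsf T}+w_+I+K_\theta^{\mathrm{mid}}+O(e^{-4P})
\]
in operator norm, where $K_\theta^{\mathrm{mid}}$ comes from $1/\Omega\le|\omega|\le\Omega$.

Let $P'=20dP$. Since $f_\theta(r)\lesssim v_\theta r^{-d}$, we have $f_\theta(r)\le e^{P'}$ for
$r\ge1/(e\Omega)$. Consider $F_\theta(y)=\max(\ln f_\theta(e^y),-P')$ for $|y|\le7P$. The slope of
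$-\ln f_\theta$ with respect to $\ln r$ is $2sr^2/(\alpha^2+r^2)$. It is at most $e^2$ times the
slope at any point of $[r/e,r]$, and hence at most $e^2\ln(f_\theta(r/e)/f_\theta(r))$. Thus
$F_\theta$ is $O(P)$-Lipschitz.

The derivative of $\ln(f_\theta/f_{\theta'})$ with respect to $r^2$ has the sign of an affine
function. So $\ln(f_\theta/f_{\theta'})$ cannot have alternating signs at four increasing radii,
and the subgraphs of the functions $y\mapsto\ln f_\theta(e^y)$ shatter no four points. Take a grid
of $[-7P,7P]\times[-P',P']$ with meshes $P^{-2}$ and $P^{-1}$. It has $O(P^5)$ points, so by (F3)
the subgraphs cut out $O(P^{15})$ subsets. Two parameters that give the same subset satisfy
$|F_\theta-F_{\theta'}|\lesssim1/P$.

Classify the parameters by this subset, and by the two numbers $\max(\ln w_\pm,-P')$ rounded to
multiples of $1/P$. There are $O(P^{19})$ classes. The truncations at $-P'$ change the matrices by
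$O(n\Omega^de^{-P'})=O(e^{-4P})$. Within one class, we therefore have
\[
K_{\theta'}\le e^{O(1/P)}K_\theta+O(e^{-4P})I\le e^{O(1/P)}K_\theta ,
\]
and symmetrically. Hence $\rho(\theta,\theta')=O(\sqrt n/P)<\epsilon$.
\end{proof}

\subsubsection{Excluding the boundary of the parameter space}

\begin{lem}\label{lem:local}
There are a compact interval $N\ni\nu_0$, a number $\bar\alpha>\alpha_0$ and an integer $C_2$ with
the following property, for large $n$. If $R\le R_n$ is a positive integer and
$\theta\in(0,+\infty)^3$ satisfies $D(\theta)\le R$, then
\[
\nu\in N,\qquad\alpha\,r_{C_2R}\le\bar\alpha,\qquad|\ln\alpha|\lesssim R .
\]
\end{lem}

\begin{proof}
\emph{Step 1: tails of the spectral density.} Let
$H_\theta(\Omega)=\int\min(f_\theta,f_\theta(\Omega))\dm$. Then
$H_{\theta_0}(\Omega)\approx\Omega^{-2\nu_0}$ for $\Omega\ge1$. By Lemma~\ref{lem:bands}(a), for
every $\theta$,
\begin{equation}\label{eq:Qlow}
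Q_\theta(\mu)\gtrsim H_\theta(C_1/r_l)|\mu|^2,\qquad\mu\in V_l .
\end{equation}
For upper bounds, take $W_k$ and $M$ with $\bar\nu=\nu_0$ and $p=1$. Let $b=2M+2$ and $l=bk$. For
any $f\ge0$, the form $\int|\hat\mu|^2f\dm$ has trace $l\int f\dm$ on $V_l$. It is thus at most
$2|\mu|^2\int f\dm$ on a subspace of dimension at least $l/2$. In particular,
$Q_\theta(\mu)\le2v_\theta|\mu|^2$ on such a subspace.

If $\nu\le\nu_0$ and $\mu\in W_k$, Markov's inequality shows that half of $Q_\theta(\mu)$ comes
from frequencies with $\alpha^2+|\omega|^2\gtrsim r_k^{-2}$. At these frequencies,
$f_\theta\lesssim\min(f_\theta,f_\theta(1/r_k))$. Hence
$Q_\theta(\mu)\lesssim H_\theta(1/r_k)|\mu|^2$ on a subspace of $V_l$ of dimension at least
$l/2-Mk=k$. This applies in particular to $\theta_0$.

By \eqref{eq:D}, there is an absolute integer $C_3$ such that $|\Delta|\le1$ on a subspace of
codimension less than $C_3R$. If $C_3R\le k\le n/b$, this subspace meets each of the subspaces
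above nontrivially. Compare the upper bound for one of $\theta,\theta_0$ with \eqref{eq:Qlow} for
the other. This gives
\begin{equation}\label{eq:three}
H_\theta(C_1/r_{bk})\lesssim r_k^{2\nu_0},\qquad
r_{bk}^{2\nu_0}\lesssim v_\theta,\qquad
r_{bk}^{2\nu_0}\lesssim H_\theta(1/r_k)\ \text{ if }\nu\le\nu_0 .
\end{equation}

\emph{Step 2: the range is not too short.} Put $\omega_1=\alpha/\sqrt s$ and
$\omega_0=\max(1,\omega_1)$. For $0<\sigma\le s$,
\begin{equation}\label{eq:shape}
e^{-|\omega|^2/\omega_1^2}\le f_\theta(\omega)/f_\theta(0)
\le\big(1+|\omega|^2/(\sigma\omega_1^2)\big)^{-\sigma}.
\end{equation}
Let $k=C_3R$ and $k'\ge bk$. If $C_1/r_{bk'}\le\omega_1$, then
$H_\theta(C_1/r_{bk'})\ge v_\theta/e$, and \eqref{eq:three} gives $r_{bk}\lesssim r_{k'}$. This
contradicts \eqref{eq:doubling} when $k'/k$ is a large constant. For such a $k'$, we thus have
$\omega_0r_{bk'}\le C_1$. Using \eqref{eq:doubling} once more, we find an integer $C_2$ with
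\begin{equation}\label{eq:range}
\omega_0r_{k_0}\le1/4,\qquad\text{where }k_0=C_2R .
\end{equation}

\emph{Step 3: $\nu$ is bounded below.} Suppose that $\nu\le\nu_0/2$. For $z,\Omega\ge1$, we have
$H_\theta(\Omega)\lesssim z^{2\nu}H_\theta(z\Omega)$. For the Lebesgue measure, this follows from
$f_\theta(z\omega)\ge z^{-2s}f_\theta(\omega)$ and a change of variables. It carries over to the
counting measure, since the two are comparable on centered balls of radius at least one.

Let $J=\lfloor\frac12\log_bn\rfloor$ and $\delta_j=t_{b^{J+j}}-t_{b^{J-j}}$ for $0\le j\le J/2$.
For $j\ge1$, combine this inequality with the third bound of \eqref{eq:three} at $k=b^{J-j}$ and
the first at $k=b^{J+j-1}$. The result is
\[
\nu_0\delta_{j-1}\le\nu\delta_j+O(1).
\]
By \eqref{eq:doubling}, there is a constant $j_1$ such that, for $j>j_1$, we have
$\delta_{j-1}\ge1$ and the $O(1)$ term is at most $\nu_0\delta_{j-1}/2$. Iterating gives
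\[
\sqrt n\ge\delta_{\lfloor J/2\rfloor}\ge\big(\nu_0/(2\nu)\big)^{\lfloor J/2\rfloor-j_1}.
\]
Since $J\approx\ln n$, this implies $\nu\gtrsim1$.

\emph{Step 4: $\nu$ is bounded above.} Let $m_0-1$ be the dimension of the space of polynomials of
degree at most $\nu_0$. Fix an integer $p\ge m_0$, put $s_1=s_0+p$, and suppose that $s\ge s_1+d$.
Put $t=2\ln\omega_0$ and $y=\ln v_\theta+\nu_0t$. Constants that depend on $p$ carry a subscript.
By \eqref{eq:shape}, $v_\theta\approx f_\theta(0)\omega_1^d$, except on the torus with
$\omega_1<1$. We claim that
\begin{equation}\label{eq:Qup}
Q_\theta(\mu)\lesssim_pv_\theta\,\omega_0^{2\nu_0+2p}\int|\hat\mu|^2(1+|\omega|^2)^{-s_1}\dm .
\end{equation}
If $\omega_1\ge1$, this follows from \eqref{eq:shape} with $\sigma=s_1$. The same is true on the
torus with $\omega_1<1$, where $f_\theta(0)\le v_\theta$. On the cube with $\omega_1<1$, test $\mu$
against $e^{-2\pi i\omega\cdot x}$ times a fixed smooth cutoff. This bounds $|\hat\mu(\omega)|^2$
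by $O_p((1+|\omega|^2)^{s_1})$ times the integral in \eqref{eq:Qup}. It remains to note that
$\int(1+|\omega|^2)^{s_1}f_\theta\dm\lesssim_pv_\theta$, by \eqref{eq:shape} with $\sigma=s_1+d$.

Apply Lemma~\ref{lem:bands}(c) to $\theta_0$ with this $p$. Call its constant $M_p$ and take
$k=\lfloor n/(2M_p)\rfloor$, so that $W_k\ne\{0\}$. Then \eqref{eq:Qup} gives
\begin{equation}\label{eq:lamn}
\lambda_n\le y-p(t_k-t)+O_p(1).
\end{equation}
Next, let $l=m_0k_0$, so that $t_l\ge t$ by \eqref{eq:range}. We claim that
\begin{equation}\label{eq:lam1}
\lambda_1\ge y-m_0(t_l-t)-O(1).
\end{equation}
If $\omega_1<1$, evaluate $\Delta$ at a Dirac mass. Otherwise, some ball of radius $r_{k_0}$
contains $m_0$ of the first $l$ points. (On the torus, lift this ball to $\RR^d$.) These points
carry a measure $\mu\ne0$ that annihilates the polynomials of degree at most $\nu_0$. By Taylor's
formula and \eqref{eq:range},
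$|\hat\mu(\omega)|\lesssim\min(1,|\omega|/\omega_0)^{\lfloor\nu_0\rfloor+1}|\mu|$. Hence
\[
Q_{\theta_0}(\mu)\lesssim\omega_0^{-2\nu_0}|\mu|^2 .
\]
Let $x_*$ be the point whose coefficient is largest in absolute value. For each of the other
$m_0-1$ points $x_j$, choose a coordinate vector $e_j$ with $|e_j\cdot(x_*-x_j)|\ge r_l$. The
trigonometric polynomial
\[
\Pi(x)=\prod_j\big(e^{2\pi i\lfloor\omega_0\rfloor e_j\cdot(x-x_j)}-1\big)
\]
vanishes at these points, and $|\Pi(x_*)|\ge(\omega_0r_l)^{m_0}$ by \eqref{eq:range}. Integrate
$\Pi(x)e^{-2\pi i\omega\cdot x}$ against $\mu$ and expand the product. This bounds
$(\omega_0r_l)^{m_0}|\mu|$ by a constant times a sum of $2^{m_0-1}$ values of $|\hat\mu|$, taken at
fixed integer translates of $\omega$ of length at most $m_0\omega_0$. Square, integrate over
$|\omega|\le\omega_0$, and use the lower bound in \eqref{eq:shape}. We get
$Q_\theta(\mu)\gtrsim v_\theta(\omega_0r_l)^{2m_0}|\mu|^2$, which proves \eqref{eq:lam1}.

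Since $l=O(\ln n)$, the bounds \eqref{eq:lamn}, \eqref{eq:lam1} and \eqref{eq:doubling} give, for
large $n$,
\[
\lambda_1-\lambda_n\ge p(t_k-t_l)-O_p(1)\ge(p/d)\ln n .
\]
But $\lambda_1-\lambda_n\le2\rho(\theta_0,\theta)\le C\ln n$ by \eqref{eq:rhoD}, with $C$ absolute.
Choosing $p>Cd$ gives a contradiction. So $s<s_0+p+d$ for this $p$.

\emph{Step 5: conclusion.} Steps 3 and 4 provide $N$, and then \eqref{eq:range} provides
$\bar\alpha$. With these choices, \eqref{eq:lower} gives $|u|+|\tau-ut_*|\lesssim R/\sqrt n$. As
$t_*\le\sqrt n$, we get $|\tau|\lesssim R$. Finally, $|\ln(v_\theta/v_{\theta_0})|\lesssim R$, and
\eqref{eq:var} yields $|\ln\alpha|\lesssim R$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sharp}}\label{app:sharp}

Use the coordinates of Appendix~\ref{app:clt} for the grid of $n-1$ points alone, with $h_3=0$.
On this grid $r_j\approx1/j$, so \eqref{eq:norms} gives $\sigma\approx\sqrt n$. Removing a point
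does not increase $\rho$, by interlacing. Hence \eqref{eq:Dtight} for the full design and
\eqref{eq:lower} for the grid show that $\hat h=O_\PP(1)$. The grid contributes \eqref{eq:lan} to
the log-likelihood ratio.

Let $q=e^{-\kappa\sqrt n}$. The remaining contribution comes from the conditional law of
$\xi(q)-\xi(0)$ given the grid. Uniformly for $\theta$ near $\theta_0$, a change of variables shows
that this increment has variance
\[
\phi\,q^{2\nu}\Big(\int_\RR|e^{2\pi i\omega}-1|^2|\omega|^{-2\nu-1}\,\mathrm d\omega+o(1)\Big).
\]
The function $k_\theta$ is H\"older of every order less than $\min(2\nu,1)$, and
$\nu_0<\min(2\nu_0,1)$. So the covariances of the increment with the grid values are
$O(q^{\nu_0+\delta})$ for some $\delta>0$. By Lemma~\ref{lem:bands}(b), the inverse covariance
matrix of the grid has polynomially bounded norm. For bounded $h$, the conditional mean is thus
uniformly $o_\PP(q^{\nu_0})$, and the conditional variance is equivalent to the variance.

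Put $y=\sqrt n\,u$. For bounded $h$ we have $\phi\to\phi_0$, so the remaining contribution is
\[
\kappa y-\tfrac12U_0^2(e^{2\kappa y}-1)+o_\PP(1),
\]
uniformly, where $U_0$ is standard normal and independent of the grid values.

Pass to a subsequence along which $G$ and $\sigma/\sqrt n$ converge. The limiting criterion is
strictly concave. After maximizing over $h_1$, the argmax theorem
\citep[Theorem~3.2.2]{vdvw} shows that $\sqrt n(\hat\nu_n-\nu_0)$ converges in distribution to the
maximizer $Y$ of
\[
y\mapsto\sqrt\iota\,U_1y-\tfrac12\iota y^2+\kappa y-\tfrac12U_0^2e^{2\kappa y}.
\]
Here $\iota>0$, and $U_1$ is standard normal and independent of $U_0$. With $\Phi$ the standard
normal distribution function,
\[
\PP(Y\le y)=\EE\,\Phi\Big(\frac{\iota y-\kappa+\kappa U_0^2e^{2\kappa y}}{\sqrt\iota}\Big).
\]
This is everywhere strictly larger than $\Phi((\iota y-\kappa)/\sqrt\iota)$. The ratio of the two
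tends to one as $y\to-\infty$, as one sees by splitting on the event $U_0^2\le e^{\kappa|y|}$. Two
normal distribution functions that are equivalent at $-\infty$ are equal. So $Y$ is nondegenerate
and not normal, and the convergence of types theorem completes the proof. \qed

\end{document}
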